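# Counting bound states slice by slice: a smaller Cwikel–Lieb–Rozenblum constant and a sharp weighted bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the best known constant in the Cwikel–Lieb–Rozenblum inequality in every dimension $d\ge3$. For $d=3$, Lieb's constant $0.1156$ from 1976 is lowered to $0.1105$ by a self-contained argument, and to $0.1090$ using a constant computed by Carvalho Corso and Ried. We also find, for every $p\ge2$ and without any symmetry assumption on $V$, the sharp constant in the bound $N(V)\le K_p\int_{\mathbb R^3}|x|^{2p-3}V^p\,dx$ on the number of bound states. Both results come from a one-dimensional reduction that resembles one used by Laptev and Solomyak for radial potentials and applies to potentials that couple the transverse channels.

## 1. Introduction

For $0\le V\in L^1_{\rm loc}(\mathbb R^d)$, let $N(V)$ be the supremum of the dimensions of subspaces of $C_c^\infty(\mathbb R^d)$ on which $\int(|\nabla f|^2-V|f|^2)\,dx$ is negative definite. This is the number of negative eigenvalues of $-\Delta-V$. A potential that changes sign is handled by passing to its positive part.

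### 1.1. Previous results

For $d\ge3$, the Cwikel–Lieb–Rozenblum (CLR) inequality [Cw, Li, Ro] states that
$$N(V)\le L_{0,d}\int_{\mathbb R^d}V^{d/2}\,dx .$$
The optimal constant $L_{0,d}$ is unknown; see [Fr, HPP]. It is usually compared with the semiclassical constant $L^{\rm cl}_{0,d}=|\mathbb S^{d-1}|/(d(2\pi)^d)$.

For $d=3,4$ the best bounds have remained those of Lieb's method [Li]:
$$L_{0,3}\le0.1156,\qquad L_{0,4}\le 6.034\,L_{0,4}^{\rm cl}.$$
Later proofs of the inequality did not improve them. The recent solution of the one-dimensional Lieb–Thirring conjecture [RS, OAI] concerns positive powers of the eigenvalues, not their number.

For $d\ge5$ the best bound is that of Hundertmark, Kunstmann, Ried and Vugalter [HKRV], optimized by Carvalho Corso and Ried [CR]. For $\mu\in L^1(\mathbb R)$ put
$$m(s)=\int_{\mathbb R}s^{i\tau}\mu(\tau)\,d\tau,\qquad F_d(\mu)=\int_0^\infty|s-m(s)|^2\,\frac{ds}{s^{d+1}},\qquad M_d=\inf_{\mu}\|\mu\|_1^{d-2}F_d(\mu),\tag{1}$$
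where the infimum is over $\mu$ with $F_d(\mu)<\infty$. This is the form of $M_d$ given in [CR, §2]. Their bound is
$$\frac{L_{0,d}}{L^{\rm cl}_{0,d}}\le C_d:=\frac{d^{d+1}}{4(d-2)^{d-2}}\,M_d .\tag{2}$$
In [CR] the variational problem is solved and its value is evaluated numerically:
$$M_3\approx0.3711857,\quad M_4\approx0.0981748,\quad M_5\approx0.0406987,\quad M_6\approx0.0208627 .$$
They also show that $\limsup_{d\to\infty}C_d\le5.342823$. For $d=3,4$, the bound (2) is weaker than Lieb's.

In three dimensions the CLR inequality is the case $p=3/2$ of the weighted family
$$N(V)\le \mathrm{const}\int_{\mathbb R^3}|x|^{2p-3}V^p\,dx,\qquad p\ge 3/2 .$$
Glaser, Martin, Grosse and Thirring [GMGT] found the optimal constant in the corresponding criterion for the *absence* of bound states:
$$K_p=\frac{(p-1)^{p-1}\,\Gamma(2p)}{4\pi\,p^p\,\Gamma(p)^2}.$$
Bounds on the *number* of bound states for radial $V$ go back to [GGM]. For general $V$ the inequality is due to Egorov and Kondratiev [EK], without the optimal constant. Heat kernel methods [BSR, FLS] give the constant $e^{p-1}K_p$.

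### 1.2. New results

For $0<\theta<1$ put $\zeta=\sqrt{1-\theta}$ and
$$c(\theta)=\int_{-\zeta}^{\zeta}\Big(1-\frac{\theta}{1-z^2}\Big)dz=2\zeta-\theta\ln\frac{1+\zeta}{1-\zeta}.$$

**Theorem A.** *For all $d\ge3$ and $0<\theta<1$,*
$$L_{0,d}\le\frac{|\mathbb S^{d-2}|}{(2\pi)^{d-1}}\;\frac{M_d}{\theta^{(d-2)/2}\,c(\theta)} .\tag{3}$$
*In particular:*

*(a) $L_{0,3}<0.1105$ and $L_{0,4}<5.77\,L^{\rm cl}_{0,4}$.*

*(b) $L_{0,d}/L^{\rm cl}_{0,d}<0.93\,C_d$ for every $d\ge3$, and*
$$\limsup_{d\to\infty}\frac{L_{0,d}}{C_d\,L^{\rm cl}_{0,d}}\le\sqrt{\frac{2\pi}{3e}} .$$

Parts (a) and (b) do not use the numerical values of $M_d$. Inserting those values into (3) gives
$$L_{0,3}<0.1090$$
and the following upper bounds on $L_{0,d}/L_{0,d}^{\rm cl}$.

| $d$ | 3 | 4 | 5 | 6 | $d\to\infty$ |
|---|---|---|---|---|---|
| previous best | 6.85 | 6.03 | 5.89 | 5.70 | 5.34 |
| Theorem A | 6.46 | 5.40 | 5.10 | 4.93 | 4.69 |

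**Theorem B.** *Let $2\le p<\infty$. For every $V\ge0$ on $\mathbb R^3$,*
$$N(V)\le K_p\int_{\mathbb R^3}|x|^{2p-3}\,V(x)^p\,dx ,\tag{4}$$
*and the constant $K_p$ is optimal. For example,*
$$N(V)\le\frac3{8\pi}\int_{\mathbb R^3}|x|\,V(x)^2\,dx .$$

The conjectured value of $L_{0,3}$ is $K_{3/2}\approx0.0780$. We do not prove this conjecture, and we leave (4) open for $3/2\le p<2$.

### 1.3. The method

Laptev and Solomyak [LS, §4] treat radial potentials in the plane by setting $r=e^t$. This turns the operator into the family $-d^2/dt^2+n^2-G(t)$, in which the transverse kinetic energy $n^2$ acts as a spectral threshold. They then count all channels at once with one *sharp one-dimensional* inequality, that of [HLT]. A related reduction appears in [GGM]. The argument needs a radial potential, because the channels must decouple.

Our argument resembles this scheme but needs no decoupling. Following Laptev and Weidl [LW], we regard the Hamiltonian as a one-dimensional operator $-d^2/dt^2+A^2-V(t)$ with operator coefficients. The threshold $A^2$ is now an operator that does not commute with $V(t)$. Proposition 1 bounds the number of bound states by an integral over $t$ of a quantity defined on a single slice. For Theorem B we use $t\propto\ln|x|$, as in [LS], and the slices are spheres. For Theorem A the slices are hyperplanes.

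Proposition 1 combines the variable phase method [Ca] with matrix oscillation theory (see, e.g., [SU]). The matrix-valued auxiliary functions of [RS, OAI] motivated this approach, but we use no result of those papers. The operator splitting in Lemma 2 is that of [Cw, HKRV, CR], applied on a slice instead of the whole space.

## 2. A one-dimensional counting inequality

Let $\mathcal H$ be a complex Hilbert space and $\mathcal D\subset\mathcal H$ a linear subspace. Let $a_t$, $t\in\mathbb R$, be Hermitian forms on $\mathcal D$ such that $t\mapsto a_t[u]$ is continuous for each $u\in\mathcal D$. Let $N$ be the supremum of the dimensions of subspaces of the algebraic tensor product $C_c^\infty(\mathbb R)\otimes\mathcal D$ on which
$$\int_{\mathbb R}\big(\|\psi'(t)\|^2+a_t[\psi(t)]\big)\,dt$$
is negative definite.

Let $T:\mathcal D\to\mathcal H$ be linear, with $\langle u,Tu\rangle>0$ for $u\neq0$. We call a finite family $(u_i)\subset\mathcal D$ *$T$-orthonormal* if $\langle u_i,Tu_j\rangle=\delta_{ij}$.

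**Proposition 1.** *Let $0\le h\in C_c(\mathbb R)$ and $0\le\Lambda\in L^1(\mathbb R)$. Suppose that*
$$\sum_i h(z_i)\big(z_i^2\,\|Tu_i\|^2-a_t[u_i]\big)\le\Lambda(t)\tag{5}$$
*for all $t$, all $T$-orthonormal families $(u_i)$ and all real numbers $z_i$. Then*
$$N\int_{\mathbb R} h(z)\,dz\le\int_{\mathbb R}\Lambda(t)\,dt .$$

*Proof.* **Step 1: reduction to matrices.** Any finite-dimensional negative subspace lies in $H^1_0((t_0,t_1);E)$ for some bounded interval and some finite-dimensional $E\subset\mathcal D$. Let $U(t)$ be the Hermitian matrix representing $a_t$ on $E$. Let $T_E>0$ be the compression of $T$ to $E$. Then $\|T_Eu\|\le\|Tu\|$ for $u\in E$.

For $t\in(t_0,t_1]$ and $z\in\mathbb R$, consider the form
$$q_{t,z}[\psi]=\int_{t_0}^t\big(\|\psi'\|^2+\langle\psi,U\psi\rangle\big)\,ds+z\,\langle\psi(t),T_E\psi(t)\rangle$$
on $\{\psi\in H^1((t_0,t);E):\psi(t_0)=0\}$. Let $n(t,z)$ be its negative index, and let $n_D(t)$ be the negative index of its restriction to $H_0^1$. Both are finite, and
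$$n_D(t)\le n(t,z)\le n_D(t_1)+\dim E .$$
Define
$$\Phi(t)=\int_{\mathbb R} h(z)\,n(t,z)\,dz .$$
Since $\Phi(t_1)\ge n_D(t_1)\int h$, it suffices to prove $\Phi(t_1)\le\int\Lambda$.

We have $\sup\|\psi\|^2\le(t-t_0)\int\|\psi'\|^2$. Hence, for $t$ close to $t_0$, the form $q_{t,z}$ is positive for all $z\in\operatorname{supp}h$, and $\Phi(t)=0$.

**Step 2: $\Phi$ is continuous.** Let $J$ be the matrix solution of
$$J''=UJ,\qquad J(t_0)=0,\qquad J'(t_0)=I .$$
The Wronskian is constant, so $J^*J'$ is Hermitian.

The form $q_{t,z}$ has a nontrivial kernel exactly when $\det\big(J'(t)+zT_EJ(t)\big)=0$. For fixed $t$ this determinant is a polynomial in $z$, and it does not vanish at $z=i$. Indeed, suppose $(J'+iT_EJ)v=0$ at $t$. Pairing with $Jv$ and taking imaginary parts gives $Jv=0$. Then also $J'v=0$, and so $v=0$. Thus, for fixed $t$, the form $q_{t,z}$ is nondegenerate for all but finitely many $z$.

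Rescale $(t_0,t)$ to $(0,1)$ and use the norm $\|\psi'\|_{L^2}$. Then $q_{t,z}$ is represented by a positive multiple of the identity plus a compact operator, and it depends norm-continuously on $t$. Its index is therefore locally constant in $t$ wherever it is nondegenerate. By dominated convergence, $\Phi$ is continuous on $(t_0,t_1]$.

**Step 3: the derivative of $\Phi$.** By the Morse index theorem, $J(t)$ is singular for only finitely many $t\in(t_0,t_1]$, and $n_D$ is constant on the open intervals between these points. On such an interval, $R=-J'J^{-1}$ is Hermitian and satisfies the Riccati equation
$$R'=R^2-U .$$
Choose a $T$-orthonormal basis $(u_i)$ of $E$ and real numbers $z_i$, all depending on $t$, with $Ru_i=z_iT_Eu_i$.

Every admissible $\psi$ splits $q_{t,z}$-orthogonally into an element of $H^1_0$ and the solution $J(\cdot)J(t)^{-1}\psi(t)$. On this solution the form equals $\langle\psi(t),(zT_E-R(t))\psi(t)\rangle$. Consequently
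$$n(t,z)=n_D(t)+\#\{i:z_i>z\}.$$
Put $H(s)=\int_{-\infty}^sh$ and $Z=T_E^{-1/2}RT_E^{-1/2}$. Then
$$\Phi(t)=n_D(t)\int h+\operatorname{Tr}H(Z(t)).$$
Both $H$ and $Z$ are $C^1$. The vectors $T_E^{1/2}u_i$ form an orthonormal eigenbasis of $Z$ with eigenvalues $z_i$. Therefore
$$\Phi'=\operatorname{Tr}\big(h(Z)Z'\big)=\sum_ih(z_i)\langle u_i,R'u_i\rangle=\sum_ih(z_i)\big(z_i^2\|T_Eu_i\|^2-a_t[u_i]\big)\le\Lambda(t).$$

So $\Phi$ is continuous, vanishes near $t_0$, and is $C^1$ with $\Phi'\le\Lambda$ outside a finite set. This gives $\Phi(t_1)\le\int\Lambda$. ∎

## 3. Proof of Theorem A

Write $x=(t,y)\in\mathbb R\times\mathbb R^{d-1}$. Let $\mathcal H=L^2(\mathbb R^{d-1})$, $\mathcal D=C_c^\infty(\mathbb R^{d-1})$ and $A=\sqrt{-\Delta_y}$.

### 3.1. Splitting the potential on a slice

**Lemma 2.** *Let $0\le w\in C_c(\mathbb R^{d-1})$, and let $\mu\in L^1(\mathbb R)$ satisfy $F_d(\mu)<\infty$. There are operators $X,Y$ on $\mathcal H$ such that*
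$$wu=XAu+YA^{1/2}u\qquad(u\in\mathcal D),$$
$$\|X\|\le\|\mu\|_1,\qquad\|Y\|_{\rm HS}^2=\frac{|\mathbb S^{d-2}|}{(2\pi)^{d-1}}\,F_d(\mu)\int w^d\,dy .$$

*Proof.* Use the conventions $0^{i\tau}=0$ and $m(0)=0$. Define the strong integral
$$X=\int_{\mathbb R}\mu(\tau)\,w^{i\tau}A^{-i\tau}\,d\tau .$$
Each operator $w^{i\tau}A^{-i\tau}$ is a contraction, so $\|X\|\le\|\mu\|_1$. For $u\in\mathcal D$, Fubini's theorem gives
$$(XAu)(y)=(2\pi)^{-(d-1)/2}\int e^{iy\cdot k}\,m\Big(\frac{w(y)}{|k|}\Big)\,|k|\,\hat u(k)\,dk .$$
Hence $wu-XAu=YA^{1/2}u$, where
$$(Yf)(y)=(2\pi)^{-(d-1)/2}\int e^{iy\cdot k}\,|k|^{1/2}\Big[\frac{w(y)}{|k|}-m\Big(\frac{w(y)}{|k|}\Big)\Big]\hat f(k)\,dk .$$
In polar coordinates,
$$\|Y\|^2_{\rm HS}=\frac{|\mathbb S^{d-2}|}{(2\pi)^{d-1}}\int dy\int_0^\infty k^{d-1}\Big|\frac{w(y)}k-m\Big(\frac{w(y)}k\Big)\Big|^2dk .$$
The substitution $s=w(y)/k$ finishes the proof. ∎

### 3.2. Proof of (3)

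A finite-dimensional negative subspace of $C_c^\infty$ stays negative under small $L^{d/2}$-perturbations of $V$. We may therefore assume $0\le V\in C_c(\mathbb R^d)$. Since $C_c^\infty(\mathbb R)\otimes\mathcal D$ is dense in $H^1(\mathbb R^d)$, the number $N(V)$ equals the number $N$ of Section 2 for
$$a_t[u]=\|Au\|^2-\|w_tu\|^2,\qquad w_t=V(t,\cdot)^{1/2}.$$

Take any $\mu$ with $F_d(\mu)<\infty$; then $\mu\ne0$. Replacing $m(s)$ by $\lambda m(s/\lambda)$ multiplies $\|\mu\|_1$ by $\lambda$ and $F_d(\mu)$ by $\lambda^{2-d}$. So we may assume $\|\mu\|_1=\sqrt\theta$ without changing the product in (1).

We apply Proposition 1 with $T=A$ and
$$h(z)=\begin{cases}1-\dfrac{\theta}{1-z^2},&|z|<\zeta,\\[4pt]0,&|z|\ge\zeta .\end{cases}$$
Fix $t$, and let $X_t,Y_t$ be given by Lemma 2 for $w_t$. If $(u_i)$ is $A$-orthonormal, then the vectors $e_i=A^{1/2}u_i$ are orthonormal in $\mathcal H$.

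Only indices with $|z_i|<\zeta$ contribute to (5). For such an index, $h_i=h(z_i)$ lies in $(0,1)$, and $\theta/(1-h_i)=1-z_i^2$. By the Cauchy–Schwarz inequality,
$$\|w_tu_i\|^2\le\big(\sqrt\theta\,\|Au_i\|+\|Y_te_i\|\big)^2\le(1-z_i^2)\|Au_i\|^2+\frac{\|Y_te_i\|^2}{h_i}.$$
Therefore
$$\sum_ih_i\big(z_i^2\|Au_i\|^2-a_t[u_i]\big)=\sum_ih_i\big(\|w_tu_i\|^2-(1-z_i^2)\|Au_i\|^2\big)\le\sum_i\|Y_te_i\|^2\le\|Y_t\|^2_{\rm HS}.$$
Since $\int h=c(\theta)$, Proposition 1 and Lemma 2 give
$$N(V)\,c(\theta)\le\frac{|\mathbb S^{d-2}|}{(2\pi)^{d-1}}\,\frac{\|\mu\|_1^{d-2}F_d(\mu)}{\theta^{(d-2)/2}}\int_{\mathbb R^d}V^{d/2}\,dx .$$
Taking the infimum over $\mu$ proves (3). ∎

### 3.3. Proof of (a) and (b)

For $3\le d\le6$ we use the following values.

| $d$ | 3 | 4 | 5 | 6 |
|---|---|---|---|---|
| $\theta$ | $17/81$ | $9/25$ | $1/2$ | $5/9$ |
| $c(\theta)$ | $\frac{16}9-\frac{17}{81}\ln17$ | $\frac85-\frac9{25}\ln9$ | $\sqrt2-\ln(1+\sqrt2)$ | $\frac43-\frac59\ln5$ |
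| $\theta^{(d-2)/2}c(\theta)$ exceeds | 0.54202 | 0.29123 | 0.18838 | 0.13555 |

**(a)** Take
$$m(s)=\begin{cases}s,&s\le1,\\ s^{-1}(1+2\ln s+2\ln^2s),&s\ge1 .\end{cases}$$
An integration by parts gives
$$\int_{\mathbb R}m(e^\sigma)e^{-i\tau\sigma}\,d\sigma=\frac1{1-i\tau}\int_0^\infty4\sigma^2e^{-(1+i\tau)\sigma}\,d\sigma=\frac8{(1-i\tau)(1+i\tau)^3}.$$
So $m$ has the form (1), with
$$\|\mu\|_1=\frac1{2\pi}\int_{\mathbb R}\frac{8\,d\tau}{(1+\tau^2)^2}=2 .$$
Moreover,
$$F_d(\mu)=\int_0^\infty\big(1-(1+2\sigma+2\sigma^2)e^{-2\sigma}\big)^2e^{-(d-2)\sigma}\,d\sigma .$$
This gives $F_3(\mu)=\frac{1861}{3125}-\frac{11}{27}$ and $F_4(\mu)=\frac{17}{648}$. Hence $M_3<0.37623$ and $M_4\le\frac{17}{162}$. By (3),
$$L_{0,3}<\frac{0.37623}{2\pi\cdot0.54202}<0.1105,\qquad\frac{L_{0,4}}{L^{\rm cl}_{0,4}}<\frac{16\cdot17}{162\cdot0.29123}<5.77 .$$

**(b)** By (2) and (3), $L_{0,d}/L^{\rm cl}_{0,d}\le r_dC_d$, where
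$$r_d=8\sqrt\pi\;\frac{\Gamma(\frac d2)}{\Gamma(\frac{d-1}2)}\;\frac{(d-2)^{d-2}}{d^d\,\theta^{(d-2)/2}c(\theta)} .$$
The table gives $r_d<0.87$ for $3\le d\le6$.

Let $d\ge7$, put $x=1/d$, and choose $\zeta^2=3/(d+1)$. By log-convexity, the ratio of Gamma functions is at most $\sqrt{(d-1)/2}$. Also, since $\zeta^2/5\ge 21x/40$,
$$c(\theta)\ge\int_{-\zeta}^\zeta(\zeta^2-z^2)(1+z^2)\,dz=\tfrac43\zeta^3\big(1+\tfrac15\zeta^2\big)\ge\tfrac43\zeta^3e^{x/2}.$$
It follows that $r_d\le\sqrt{2\pi/3}\;e^{g(x)-x/2}$, where
$$g(x)=\tfrac12\ln(1-x)+\frac{(1-2x)\ln(1-2x)+(1+x)\ln(1+x)}{2x}.$$
The second term of $g$ equals
$$-\frac12+\sum_{k\ge2}\frac{2^k+(-1)^k}{2k(k-1)}\,x^{k-1}\le-\frac12+\frac54x+\frac{3x^2}{4(1-2x)} .$$
The first term is at most $-x/2-x^2/4$. Hence $g(x)\le-\frac12+\frac34x+x^2$ for $x\le1/7$, and
$$r_d\le\sqrt{\frac{2\pi}{3e}}\;\exp\Big(\frac1{4d}+\frac1{d^2}\Big)<0.93 .$$
This proves both claims in (b). ∎

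## 4. Proof of Theorem B

Let $\sigma$ be the normalized surface measure on $\mathbb S^2$. Let $\mathcal H=L^2(\mathbb S^2,\sigma)$, and let $\mathcal D$ be the space of finite sums of spherical harmonics. Put $b_l=2l+1$. The projection $\Pi_l$ onto the harmonics of degree $l$ has kernel $b_lP_l(\omega\cdot\omega')$, where $P_l$ is the Legendre polynomial. Write $u^\perp=u-\Pi_0u$.

Define
$$B=(1-4\Delta_{\mathbb S^2})^{1/2}=\sum_lb_l\Pi_l,\qquad T=\sum_lT_l\Pi_l,$$
where $T_0=1$ and $T_l=\sqrt{b_l^2-2}$ for $l\ge1$. Then
$$\|Bu\|^2=\|Tu\|^2+2\|u^\perp\|^2,\qquad T_l\ge1,\qquad T_l^2\ge\tfrac79\,b_l^2 .\tag{6}$$

### 4.1. An inequality on the sphere

**Lemma 3.** *Let $(u_i)$ be $T$-orthonormal, let $0\le g_i\le s$, and put $\rho=\sum_ig_i|u_i|^2$. Then*
$$\int\rho^2\,d\sigma\le\sum_ig_i^2\|Tu_i\|^2+2s\sum_ig_i\|u_i^\perp\|^2 .$$

*Proof.* Let $\gamma=\sum_ig_i|u_i\rangle\langle u_i|$, so that $\rho(\omega)=\gamma(\omega,\omega)$. By $T$-orthonormality, $\gamma T\gamma=\sum_ig_i^2|u_i\rangle\langle u_i|$. Hence
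$$\sum_ig_i^2\|Tu_i\|^2=\operatorname{Tr}(T^2\gamma T\gamma)=Q(\gamma),$$
where
$$Q(\eta)=\sum_{l,k}w_{lk}\,\|\Pi_l\eta\Pi_k\|^2_{\rm HS},\qquad w_{lk}=\tfrac12T_lT_k(T_l+T_k).$$

The operator $\gamma$ acts on a finite sum of spaces of spherical harmonics. The group $SO(3)$ acts by conjugation on the operators on this space, and it preserves $Q$. Write $\gamma=\sum_L\gamma_L$ for the decomposition into isotypic components of angular momentum $L$. These components are $Q$-orthogonal.

Restriction of a kernel to the diagonal commutes with rotations. So $\rho_L(\omega)=\gamma_L(\omega,\omega)$ is a spherical harmonic of degree $L$, and
$$\int\rho^2\,d\sigma=\sum_L\|\rho_L\|^2,\qquad Q(\gamma)=\sum_LQ(\gamma_L).$$

*The component $L=0$.* This is the rotation average $\gamma_0=\sum_lc_l\Pi_l$, with $c_l=\operatorname{Tr}(\Pi_l\gamma)/b_l\ge0$. Thus $\rho_0=c_0+\tau$, where
$$\tau=\sum_{l\ge1}b_lc_l=\sum_ig_i\|u_i^\perp\|^2 .$$
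Since $T1=1$, Bessel's inequality for the inner product $\langle\cdot,T\cdot\rangle$ gives
$$c_0=\sum_ig_i|\langle u_i,T1\rangle|^2\le s .$$
By (6),
$$\sum_{l\ge1}\frac{b_l}{T_l^3}\le\Big(\frac97\Big)^{3/2}\Big(\frac{\pi^2}8-1\Big)<1 .$$
The Cauchy–Schwarz inequality therefore gives $\tau^2\le\sum_{l\ge1}T_l^3b_lc_l^2=Q(\gamma_0)-c_0^2$. Hence
$$\|\rho_0\|^2=(c_0+\tau)^2\le Q(\gamma_0)+2s\tau .$$

*The components $L\ge1$.* It remains to show that $\|\rho_L\|^2\le Q(\gamma_L)$. Let $\varphi$ be a normalized harmonic of degree $L$, viewed as a multiplication operator. Then $\langle\varphi,\rho_L\rangle=\operatorname{Tr}(\bar\varphi\gamma_L)$, and so
$$|\langle\varphi,\rho_L\rangle|^2\le Q(\gamma_L)\sum_{l,k}\frac{\|\Pi_l\varphi\Pi_k\|_{\rm HS}^2}{w_{lk}} .\tag{7}$$
By the Funk–Hecke formula,
$$\|\Pi_l\varphi\Pi_k\|^2_{\rm HS}=\frac{b_lb_k}2\int_{-1}^1P_lP_kP_L\,dx .$$
In particular these integrals are nonnegative. By (6), $w_{lk}\ge(7/9)^{3/2}\,b_lb_k\,(l+k+1)$. So the sum in (7) is at most $(9/7)^{3/2}\kappa_L$, where
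$$\kappa_L=\sum_{l,k\ge0}\frac1{2(l+k+1)}\int_{-1}^1P_lP_kP_L\,dx .$$

Write $(l+k+1)^{-1}=\int_0^1r^{l+k}\,dr$ and use $\sum_lr^lP_l(x)=(1-2rx+r^2)^{-1/2}$. This yields
$$\kappa_L=\frac12\int_0^1\!\int_{-1}^1\frac{P_L(x)\,dx\,dr}{1-2rx+r^2}=\frac14\int_0^\pi(\pi-\alpha)\,P_L(\cos\alpha)\,d\alpha .$$
We now use the classical expansion
$$P_L(\cos\alpha)=\sum_{j=0}^L\beta_j\beta_{L-j}\cos\big((L-2j)\alpha\big),\qquad \beta_j=4^{-j}\binom{2j}j .$$
Its coefficients are positive and sum to $1$. The integral $\int_0^\pi(\pi-\alpha)\cos(n\alpha)\,d\alpha$ equals $\pi^2/2$ for $n=0$, equals $2/n^2$ for odd $n$, and vanishes for even $n\ne0$. Therefore
$$\kappa_L\le\frac12\quad(L\text{ odd}),\qquad \kappa_L=\frac{\pi^2}8\,\beta_{L/2}^2\le\frac{\pi^2}{32}\quad(L\ge2\text{ even}).$$
In both cases $(9/7)^{3/2}\kappa_L<1$. Taking the supremum over $\varphi$ in (7) gives $\|\rho_L\|^2\le Q(\gamma_L)$. Summing over $L$ proves the lemma. ∎

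**Lemma 4.** *Let $1<q\le2$. Let $(u_i)$ be $T$-orthonormal, let $0\le h_i\le1$, and put $\rho=\sum_ih_i|u_i|^2$. Then*
$$\int\rho^q\,d\sigma\le\sum_ih_i^q\|Tu_i\|^2+2\sum_ih_i\|u_i^\perp\|^2 .$$

*Proof.* The case $q=2$ is Lemma 3, so let $q<2$. For $s>0$ and $x\ge0$ put
$$G_s(x)=\min(x,s)^2+2s(x-s)_+ .$$
This function is $2s$-Lipschitz and at most $x^2$. Hence $G_s(x+y)\le x^2+2sy$ for $x,y\ge0$.

Split $\rho$ according to $h_i=\min(h_i,s)+(h_i-s)_+$. Apply Lemma 3 to the first part, whose weights are at most $\min(s,1)$. For the second part use $\|u_i\|\le\|Tu_i\|$. We obtain
$$\int G_s(\rho)\,d\sigma\le\sum_iG_s(h_i)\|Tu_i\|^2+2\min(s,1)\sum_ih_i\|u_i^\perp\|^2 .$$
Integrate this over $s>0$ against $d\nu=\frac12q(q-1)(2-q)\,s^{q-3}\,ds$. Direct computation gives
$$\int G_s(x)\,d\nu=x^q,\qquad\int2\min(s,1)\,d\nu=q\le2 ,$$
and the lemma follows. ∎

### 4.2. Proof of (4)

We may assume that the right side of (4) is finite. By Hölder's inequality, convergence in $L^p(|x|^{2p-3}dx)$ implies convergence in $L^1_{\rm loc}(\mathbb R^3)$. By approximation we may therefore assume $0\le V\in C_c(\mathbb R^3\setminus\{0\})$.

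Substitute $x=e^{2t}\omega$ and put
$$\psi(t,\omega)=e^tf(e^{2t}\omega),\qquad W(t,\omega)=4|x|^2V(x).$$
For $f\in C_c^\infty(\mathbb R^3\setminus\{0\})$,
$$\int_{\mathbb R^3}\big(|\nabla f|^2-V|f|^2\big)dx=2\pi\int_{\mathbb R}\big(\|\psi'\|^2+a_t[\psi]\big)dt,\qquad a_t[u]=\|Bu\|^2-\int W(t,\cdot)\,|u|^2\,d\sigma .$$
We also have
$$\iint W^p\,d\sigma\,dt=\frac{4^p}{8\pi}\int_{\mathbb R^3}|x|^{2p-3}V^p\,dx .\tag{8}$$
The functions $f$ with $\psi\in C_c^\infty(\mathbb R)\otimes\mathcal D$ are dense in $H^1(\mathbb R^3)$. So $N(V)$ equals the number $N$ of Section 2.

Let $q=p/(p-1)\in(1,2]$ and $h(z)=(1-z^2)_+^{p-1}$. Then
$$(1-z^2)\,h(z)=h(z)^q,\qquad\int h=\frac{\sqrt\pi\,\Gamma(p)}{\Gamma(p+\frac12)} .$$
Given a $T$-orthonormal family $(u_i)$ and real numbers $z_i$, put $h_i=h(z_i)$ and $\rho=\sum_ih_i|u_i|^2$. By (6), Lemma 4 and Young's inequality,
$$\begin{aligned}\sum_ih_i\big(z_i^2\|Tu_i\|^2-a_t[u_i]\big)&=\int W\rho\,d\sigma-\sum_ih_i^q\|Tu_i\|^2-2\sum_ih_i\|u_i^\perp\|^2\\&\le\int(W\rho-\rho^q)\,d\sigma\;\le\;\frac{(p-1)^{p-1}}{p^p}\int W^p\,d\sigma .\end{aligned}$$
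Proposition 1 now gives
$$N(V)\le\frac{(p-1)^{p-1}\,\Gamma(p+\frac12)}{p^p\,\sqrt\pi\,\Gamma(p)}\iint W^p\,d\sigma\,dt .\tag{9}$$
By (8) and the duplication formula for $\Gamma$, this is exactly (4).

### 4.3. Optimality

As in [GMGT], take
$$W(t)=\frac p{p-1}\,\cosh^{-2}\!\Big(\frac t{p-1}\Big),\qquad\psi(t)=\cosh^{-(p-1)}\!\Big(\frac t{p-1}\Big).$$
Then $\psi\in H^1(\mathbb R)$ and $-\psi''+\psi=W\psi$. For this $W$ the right side of (9) equals $1$.

Let $V$ be the corresponding potential on $\mathbb R^3$, and let $\varepsilon>0$. A compactly supported approximation of $\psi$ shows that $N((1+\varepsilon)V)\ge1$, while the right side of (4) for $(1+\varepsilon)V$ equals $(1+\varepsilon)^p$. Letting $\varepsilon\to0$ shows that $K_p$ cannot be lowered. ∎
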